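\documentclass[12pt,leqno,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\renewcommand{\b}{\beta}
\renewcommand{\d}{\delta}
\renewcommand{\l}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\newcommand{\E}{{\bf E}}
\renewcommand{\P}{{\bf P}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lead}{Lead}

\title[Bernoulli convolutions]{Absolute continuity of Bernoulli convolutions for transcendental parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Bernoulli convolution $\mu_\l$ has a density in $L^2$ for every transcendental
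$\l\in(1/2,1)$ such that $\sum_{n\le N}\|x\l^{-n}\|^2$ grows slightly faster than $\log N$,
uniformly in $x\in[1,1/\l]$. For biased Bernoulli convolutions, growth of order $\log N$ is necessary.
It follows that the singular parameters form a null set for the Hausdorff measure with gauge
$\exp(-(\log\log r^{-1})^{2+\e})$.
\end{abstract}

\maketitle

\section{Introduction}

For $\l\in(1/2,1)$ and $p\in(0,1)$, the Bernoulli convolution $\mu_{\l,p}$ is the distribution of
$\sum_{n\ge0}\pm\l^n$, where the signs are independent and each is $+$ with probability $p$.
We put $\mu_\l=\mu_{\l,1/2}$.

Erd\H os \cite{E1} showed that $\mu_\l$ is singular if $1/\l$ is a Pisot number, using the fact that the powers
of such a number are very close to integers. Writing $\|\cdot\|$ for the distance to $\Z$, we measure this property by
\[
\psi_\l(N)=\min_{1\le x\le 1/\l}\ \sum_{n=0}^N\|x\l^{-n}\|^2 .
\]
By a theorem of Pisot (see \cite{Sa}), $\psi_\l$ is bounded if and only if $1/\l$ is a Pisot number.
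Our main result says that for a transcendental parameter, nothing but very slow growth of $\psi_\l$
can prevent absolute continuity.

\begin{thm}\label{th:main}
Let $\l\in(1/2,1)$ be transcendental and suppose that
\begin{equation}\label{eq:dini}
\sum_{j=1}^\infty\frac1{1+\psi_\l(2^j)}<\infty .
\end{equation}
Then $\mu_\l$ is absolutely continuous with density in $L^2$.
The same holds for $\mu_{\l,p}$ whenever $p^2+(1-p)^2<\l$.
\end{thm}

There is no $L^2$ density when $p^2+(1-p)^2>\l$, see \cite{PS}.
Condition \eqref{eq:dini} holds as soon as $\psi_\l(N)\ge\log N(\log\log N)^{1+\e}$ for large $N$.
The following easy converse shows that, for biased measures, at most the factor $(\log\log N)^{1+\e}$ can be dispensed with.

\begin{prp}\label{pr:converse}
If $p\ne1/2$ and $\mu_{\l,p}$ has a density in $L^2$, then there is $c>0$ such that $\psi_\l(N)\ge c\log N$ for all large $N$.
\end{prp}

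Very few parameters violate \eqref{eq:dini}, and this gives an unconditional result.

\begin{thm}\label{th:gauge}
There is a set $\cE\subset(1/2,1)$ that has zero Hausdorff measure with respect to the gauge
\[
\varphi_\e(r)=\exp\big(-(\log\log r^{-1})^{2+\e}\big)
\]
for every $\e>0$, and has the following property.
If $\l\in(1/2,1)\setminus\cE$ and $p^2+(1-p)^2<\l$, then $\mu_{\l,p}$ is absolutely continuous with density in $L^2$.
\end{thm}

To our knowledge, the best previous bound on the set of singular parameters was that its Hausdorff dimension is $0$.
That corresponds to the gauges $r^\e$.

Two natural goals are not reached here. We do not show that the singular parameters are countable,
and we cannot verify \eqref{eq:dini} for a given constant such as $2/\pi$.
Theorem \ref{th:main} reduces both to a quantitative form of Pisot's theorem.

\subsection{Background}

We refer to \cite{PSS} for the early history and take $p=1/2$ in this discussion.
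Solomyak \cite{So} proved that $\mu_\l$ has a density in $L^2$ for almost every $\l\in(1/2,1)$.
Hochman \cite{H} proved that $\dim\mu_\l=1$ outside a set of dimension $0$.
Shmerkin \cite{Sh1} deduced absolute continuity outside a set of Hausdorff dimension $0$,
and $L^q$ densities were obtained outside such a set in \cite{SS,Sh2}.

These results on absolute continuity have two inputs. One is a statement of full dimension.
The other is power decay of the Fourier transform, which is supplied by the argument of Erd\H os \cite{E2} and Kahane \cite{Ka}
in the form $\psi_\l(N)\ge cN$. Each input has its own exceptional set.

For Hausdorff dimension, the first exceptional set is now known to be countable.
Varj\'u \cite{V2}, building on his work with Breuillard \cite{BV}, proved that $\dim\mu_\l=1$ for all transcendental $\l\in(1/2,1)$.
The dimension formula for arbitrary self-similar measures on the line was recently proved by OpenAI \cite{O1} and by Kittle and Kogler \cite{KK1}.
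Our main contribution concerns the second input: we replace $cN$ by roughly $\log N$.

Varj\'u \cite{V1} was the first to prove absolute continuity by a method that needs no power decay.
He showed that $\mu_\l$ is absolutely continuous if $\l$ is algebraic and close enough to $1$ in terms of its Mahler measure,
by establishing that the missing entropy at scale $2^{-n}$ is summable in $n$.
His method was developed further in \cite{Ki,KK2}. It uses the separation properties of algebraic numbers.

In the opposite direction, $\mu_\l$ was recently shown to be singular for some $\l$ such that $1/\l$ is not Pisot,
including the case of quartic Salem numbers \cite{O2}, see also \cite{CFMZ}.
The preprint \cite{O2} also characterizes singularity through approximation by certain finite sets of algebraic units.
All known singular parameters in $(1/2,1)$ are algebraic.

\subsection{The strategy of the proof}

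We show that the Fourier transform is in $L^2$. Write $\b=1/\l$ and $\widehat\mu(y)=\int e^{\pi ixy}d\mu(x)$. Then
\[
|\widehat\mu_{\l,p}(y)|^2=\prod_{n\ge0}\Phi_p(\l^ny),\qquad \Phi_p(x)=1-4p(1-p)\sin^2\pi x .
\]
We compare $p$ with a more biased parameter $q\neq1/2$. Put
\[
W_m(y)=\prod_{n=0}^{m-1}\Phi_q(\l^ny),\qquad W=\lim_{m\to\infty} W_m,\qquad E(y)=\sum_{n\ge0}\|\l^ny\|^2 .
\]
We call $E(y)$ the energy of the frequency $y$. If $q(1-q)<p(1-p)$, then
\begin{equation}\label{eq:margin}
|\widehat\mu_{\l,p}(y)|^2\le W(y)\,2^{-\kappa E(y)}
\end{equation}
for some $\kappa>0$. Indeed, $\Phi_q\le1$ and $\Phi_q(x)-\Phi_p(x)\ge c\|x\|^2$.
So it is enough to prove that the integers of energy at most $k$ have total $W$-weight $2^{o(k)}$.

The first step is a much weaker estimate. Define
\[
Z_m=\int\frac{W_m(v)}{1+\l^{2m}v^2}\,dv,\qquad g=g(\l,q)=\lim_{m\to\infty}\frac{\log Z_m}m .
\]
The limit exists, and $g=0$ means that $\mu_{\l,q}$ has correlation dimension $1$.

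\begin{thm}\label{th:dim}
If $\l\in(1/2,1)$ is transcendental, $q\neq1/2$ and $q^2+(1-q)^2\le\l$, then $g(\l,q)=0$.
\end{thm}

This is an $L^2$ form of Varj\'u's theorem \cite{V2}. Under exponential separation it follows from \cite{Sh2}.
We need it without that hypothesis, so we include a proof.
As in \cite{KK1,O1}, the proof adds up entropy over all scales, however far apart they are, but it works with frequencies.
If $g>0$, there is a random frequency with positive entropy.
We show that a sum of many copies of it equidistributes on a torus, and that this is incompatible with its large weight.
The increase of entropy under repeated convolution goes back to Lindenstrauss, Meiri and Peres \cite{LMP},
and the use of the Berry--Esseen theorem for this purpose is taken from Hochman \cite{H}.

For $y\ne0$, let $\ell(y)$ be the integer with $\b^{\ell(y)}\le|y|<\b^{\ell(y)+1}$. For $\cF\subset\Z$, put
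\[
\Lead(\cF)=\{\ell(y-y'):y,y'\in\cF,\ y\ne y'\}.
\]
These are the scales at which $\cF$ branches.
Condition \eqref{eq:dini} says that two frequencies cannot separate and then both stay cheap in energy for long.
We use this to split the integers of energy at most $k$ into $2^{\e k}$ classes, each of which branches only inside $\e k$ intervals of some length $L$.

The difficulty is that $L$ is large in terms of $\e$, so the obvious bound $2^{CL\e k}$ for the weight of a class is useless.
The following result removes the factor $L$.

\begin{thm}\label{th:few}
Suppose that $g(\l,q)=0$. For every $L\in\Z_{>0}$ and $\e>0$, there is $C$ such that the following holds.
Let $\cF\subset\Z$ be finite, and suppose that $\Lead(\cF)$ is contained in a union of $s$ intervals of the form $[iL,(i+1)L)$. Then
\[
\sum_{y\in\cF}W(y)\,2^{-\e E(y)}\le C\,2^{10s}.
\]
\end{thm}

To prove it, we add up independent random elements of $\cF$ dilated by random powers of $\l$.
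We take few enough copies that they rarely interfere, but enough that they occupy a fixed positive proportion of the scales.
If $\cF$ were too heavy, the sum would force $g>0$.

\subsection{Examples}

Theorem \ref{th:gauge} shows that very little randomness in $\l$ is needed for absolute continuity.
Fix any $\l_0\in[1/2,1)$, for instance the reciprocal of the golden ratio. Put $n_k=k+\lfloor2^{k^{1/3}}\rfloor$ and
\[
\l=\l_0+\sum_{k\ge k_0}\omega_k2^{-n_k},
\]
where $\omega_k\in\{0,1\}$ are independent fair bits and $k_0$ is large enough that $\l<1$.
Only about $(\log N)^3$ of the first $N$ binary places are perturbed.
An interval of length $2^{-n_k}$ contains $\l$ with probability $O(2^{-k})$, so an interval of length $r$
does so with probability $O(\varphi_{1/2}(r))$. Hence $\mu_\l$ almost surely has a density in $L^2$.

\subsection{Notation}

Logarithms and entropies are in base $2$.
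The letters $c$ and $C$ denote positive constants that may change from line to line.
They depend only on $\l$, $p$ and $q$ unless we say otherwise. Intervals of scales are intervals of integers.

\subsection{The organization of this paper}

Section \ref{sc:basic} collects elementary facts about the weights.
Theorems \ref{th:dim} and \ref{th:few} are proved in Sections \ref{sc:dim} and \ref{sc:few}, which are independent of each other.
Section \ref{sc:ac} contains the proofs of Theorem \ref{th:main}, Proposition \ref{pr:converse} and Theorem \ref{th:gauge}.

\section{Basic properties of the weights}\label{sc:basic}

In Sections \ref{sc:basic}--\ref{sc:few}, we fix $\l\in(1/2,1)$ and $q\ne1/2$.
Then $\Phi_q\ge(1-2q)^2>0$, so $V=-\log\Phi_q$ is smooth, even and $1$-periodic, and $0\le V(x)\le C\|x\|^2$.
For $I\subset\Z_{\ge0}$, put
\[
V(y;I)=\sum_{n\in I}V(\l^ny),\qquad E(y;I)=\sum_{n\in I}\|\l^ny\|^2 .
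\]
Both are Lipschitz in $y$ with constant $C\l^{\min I}$.
In particular, $W_m$ and $W$ vary by a bounded factor on each interval of length $1$.

Define
\[
Y_m(y)=\int\frac{W_m(y+v)}{1+\l^{2m}v^2}\,dv .
\]
We have $\Phi_q(x)=q^2+(1-q)^2+2q(1-q)\cos2\pi x$, and the Fourier transform of $1/(1+v^2)$ is positive.
Hence there is a finite expansion
\begin{equation}\label{eq:positive}
Y_m(y)=\sum_{d}b_de^{2\pi idy},\qquad b_d\ge0,\qquad\sum_db_d=Z_m .
\end{equation}
Therefore, for any interval $I$ of length at most $\b^m$ and any $y\in I$,
\begin{equation}\label{eq:local}
\int_IW_m(v)\,dv\le2Y_m(y)\le2Z_m .
\end{equation}

Write $W_{m+n}(v)=W_m(v)W_n(\l^mv)$. The function $W_n(\l^mv)/(1+\l^{2m+2n}v^2)$ varies by a bounded factor
on each interval of length $\b^m$. Applying \eqref{eq:local} on these intervals gives $Z_{m+n}\le CZ_mZ_n$.
Also $Z_m\ge c$. So the limit $g$ exists, $g\ge0$, and
\begin{equation}\label{eq:growth}
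c\,2^{gm}\le Z_m\le2^{(g+o(1))m}.
\end{equation}

For $n\in\Z$, let $\cP_n$ be the partition of $\R$ into half-open dyadic intervals of length
$2^{\lfloor n\log\b\rfloor}\in(\b^n/2,\b^n]$. These partitions are nested.
We write $[x]_n$ for the atom of $\cP_n$ containing $x$.
For a bounded random variable $X$ and $a\le b$, we put
\[
H(X;a|b)=H([X]_a)-H([X]_b)=H\big([X]_a\,\big|\,[X]_b\big)\ge0 .
\]

\begin{lem}\label{lm:gibbs}
Let $n,r\ge0$, and let $X$ take values in a single atom $Q\in\cP_{n+r}$. Then for every $y\in Q$,
\[
H([X]_n)-\E\,V(X;[n,n+r))\le\log Y_r(\l^ny)+C .
\]
Consequently, for every bounded random variable $X$,
\begin{equation}\label{eq:gibbs}
H(X;n|n+r)-\E\,V(X;[n,n+r))\le\log Z_r+C .
\end{equation}
\end{lem}

\begin{proof}
For an atom $R\subset Q$ of $\cP_n$, let $p_R=\P(X\in R)$ and $t_R=\sup_{x\in R}W_r(\l^nx)$.
The left hand side is at most $\sum p_R\log(t_R/p_R)$, which is at most $\log\sum t_R$ by Jensen's inequality.
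Since $t_R\le C\int_{\l^nR}W_r$, the first claim follows from \eqref{eq:local}.
The second follows by conditioning on $[X]_{n+r}$.
\end{proof}

\section{Correlation dimension for transcendental parameters}\label{sc:dim}

In this section we prove Theorem \ref{th:dim}, after three lemmas.

\subsection{Entropy on a torus}

Let $\l$ be transcendental, $m\ge1$ and $0<\eta\le1/2$. Put $\T=\R/\Z$ and define the homomorphism
\[
u:\R\to\T^m,\qquad u(y)=(y,\l y,\dots,\l^{m-1}y).
\]
Let $U$ be uniform on $[0,\eta]^m\subset\T^m$.
If $X$ is independent of $U$ and has law $\nu$, let $F(\nu)\le0$ be the differential entropy of $u(X)+U$.
It does not change when $\nu$ is translated. For two laws $\nu_0,\nu_1$, put
\[
J(\nu_0,\nu_1)=F\Big(\frac{\nu_0+\nu_1}2\Big)-\frac{F(\nu_0)+F(\nu_1)}2 .
\]
This is the mutual information between a fair bit $B$ and $u(X)+U$, where $X$ has law $\nu_B$.
Hence $J$ takes values in $[0,1]$ and is jointly convex.
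By the data processing inequality, it does not increase when both arguments are convolved with the same probability measure.

For $l\in\Z$, let $\chi_l$ be the uniform distribution on $[0,2^l]$, and put
\[
d_l(\nu)=J(\nu,\nu*\d_{2^l}),\qquad w_l=d_l(\chi_l).
\]
Then $d_l$ is convex and does not increase under convolution, and $0\le w_l\le1$.

\begin{lem}\label{lm:torus}
We have $\sum_{l\in\Z}w_l=m\log\eta^{-1}$, and every probability measure $\nu$ satisfies
\begin{equation}\label{eq:telescope}
-F(\nu)\le2\sum_{l\in\Z}d_l(\nu*\chi_l*\chi_l).
\end{equation}
Moreover, $d_l(\nu*\chi_l*\chi_l)\le w_l$. If
\begin{equation}\label{eq:flat}
\nu*\chi_l\ge(1-\d)\,\tau*\chi_{l+j}*\chi_{l+j}
\end{equation}
for some $0<\d<1$, $j\ge1$ and some probability measure $\tau$, then
\[
d_l(\nu*\chi_l*\chi_l)\le2^{-j}w_{l+j}+\d w_l .
\]
\end{lem}

\begin{proof}
Since $\chi_{l+1}=\chi_l*(\d_0+\d_{2^l})/2$, we have $F(\chi_{l+1})-F(\chi_l)=w_l$ and
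\begin{align*}
F(\nu*\chi_{l+1}*\chi_{l+1})-F(\nu*\chi_l*\chi_l)
&=d_l(\nu*\chi_l*\chi_l)+d_l(\nu*\chi_l*\chi_{l+1})\\
&\le2d_l(\nu*\chi_l*\chi_l).
\end{align*}
All densities on $\T^m$ that occur here are bounded by $\eta^{-m}$.
As $l\to\infty$, they tend to $1$ by the Kronecker--Weyl theorem, because $1,\l,\dots,\l^{m-1}$ are rationally independent.
As $l\to-\infty$, they converge in $L^1$ to the densities associated with $\d_0$ and $\nu$, respectively.
Summing over $l$ and using $F(\d_0)=m\log\eta$ gives the first two claims.
The third is monotonicity under convolution.

For the last claim, let $\alpha$ be uniform on $[2^l,2^{l+j}]$. Then
\begin{align*}
\chi_{l+j}&=2^{-j}\chi_l+(1-2^{-j})\alpha,\\
\chi_{l+j}*\d_{2^l}&=2^{-j}\chi_l*\d_{2^{l+j}}+(1-2^{-j})\alpha .
\end{align*}
Convolving both identities with $\chi_{l+j}$ and using joint convexity, we get
\[
d_l(\chi_{l+j}*\chi_{l+j})\le2^{-j}d_{l+j}(\chi_l*\chi_{l+j})\le2^{-j}w_{l+j}.
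\]
By \eqref{eq:flat}, we can write $\nu*\chi_l=(1-\d)\tau*\chi_{l+j}*\chi_{l+j}+\d\tau'$ with a probability measure $\tau'$.
Convolve this with $\chi_l$ and use the convexity of $d_l$.
\end{proof}

\subsection{Sums of many independent variables}

We recall the Berry--Esseen theorem \cite[Section XVI.5]{Fe} in the following form.
Suppose that finitely many independent random variables each take values in an interval of length $b$, and their sum has variance $\s^2>0$.
Then the distribution function of the sum differs from that of the Gaussian with the same mean and variance by at most an absolute constant times $b/\s$.

\begin{lem}\label{lm:flat}
For every $0<\d<1$ and $j\ge1$, there is $j_0\ge1$ such that the following holds for every $c_0>0$
and every $k$ that is sufficiently large in terms of $\d,j,c_0$.
Let $l\in\Z$ and $b=2^{l-j_0}$.
Let $X_1,\dots,X_{2k}$ be independent, each with values in an interval of length $b$, and suppose that at least $k$ of them have variance at least $c_0b^2$.
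Let $S$ be a random variable with
\[
\P\Big(\Big|S-\sum X_i\Big|>b\Big)\le k^{-1/2}.
\]
Then the law $\nu$ of $S$ satisfies \eqref{eq:flat} for some $\tau$.
\end{lem}

\begin{proof}
We may assume that $\sum X_i$ has mean $0$. Its variance satisfies $kc_0b^2\le\s^2\le2kb^2$.
Let $\gamma$ be the centered Gaussian density of variance $\s^2$.
Since $k^{-1/2}\le2b/\s$, the distribution functions of $\nu$ and $\gamma$ differ by at most $C_1b/\s$, with $C_1$ absolute.
So the density of $\nu*\chi_l$ at $x$ is at least
\[
\min_{[x-2^l,x]}\gamma-2C_12^{-j_0}/\s .
\]

Choose $R=R(\d)$ such that $\gamma$ gives mass at least $1-\d/2$ to $[-(R-1)\s,(R-1)\s]$,
and let $\tau$ be $\gamma$ conditioned on this interval.
Choose $j_0$ such that $2C_12^{-j_0}/\s\le\d\gamma(x)/8$ for $|x|\le R\s$.
If $k$ is large, then $2^{l+j+1}\le\s$, and $\gamma$ varies by a factor of at most $1+\d/8$ on every interval of length $2^{l+j+1}$ that meets $[-R\s,R\s]$.
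Then $\nu*\chi_l$ has density at least $(1-\d/4)\gamma$ on $[-R\s,R\s]$.
On the other hand, $\tau*\chi_{l+j}*\chi_{l+j}$ is supported in this interval and has density at most $(1+\d/8)(1-\d/2)^{-1}\gamma$.
This gives \eqref{eq:flat}.
\end{proof}

\subsection{A random frequency}

Let $T$ be a large integer. By \eqref{eq:growth} and the definition of $Z_T$, there is an interval $I$ of length $\b^T$ with $\int_IW_T\ge c2^{gT}$.
Let $X$ take values in $I$ and have density proportional to $W_T$.
The entropy $H([X]_0)$ is at least the differential entropy of $X$, so
\begin{equation}\label{eq:pressure}
H([X]_0)-\E\,V(X;[0,T))\ge\log\int_IW_T\ge gT-C .
\end{equation}
For $n,r\ge0$, define the random variable
\[
\theta_{n,r}=H\big([X]_n\,\big|\,X\in Q\big)-\E\big[V(X;[n,n+r))\,\big|\,X\in Q\big],
\]
where $Q=[X]_{n+r}$.

\begin{lem}\label{lm:typical}
Let $0<\e<1$, let $r$ be sufficiently large in terms of $\e$, and let $T$ be sufficiently large in terms of $\e$ and $r$.
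If $n$ is uniform in $[0,T)$ and independent of $X$, then $\theta_{n,r}\ge(g-\e)r$ with probability at least $1-\e$.
\end{lem}

\begin{proof}
By Lemma \ref{lm:gibbs} and \eqref{eq:growth}, we always have $\theta_{n,r}\le(g+\e^2/4)r$.
Note that $H([X]_n)\ge H([X]_0)$ minus $Cr$ for $0\le n<r$, and that $H([X]_n)\le Cr$ for $n>T-r$.
Telescoping and using \eqref{eq:pressure}, we get
\[
\sum_{n=0}^{T-r}\E\,\theta_{n,r}\ge r\big(H([X]_0)-\E\,V(X;[0,T))\big)-Cr^2\ge grT-Cr^2 .
\]
So the mean of $\theta_{n,r}$ over $n\le T-r$ is at least $(g-\e^2/4)r$ for large $T$.
By Markov's inequality, $\theta_{n,r}<(g-\e)r$ has probability at most $\e/2$ given $n\le T-r$.
The event $n>T-r$ has probability at most $\e/2$.
\end{proof}

\subsection{Proof of Theorem \ref{th:dim}}

Suppose to the contrary that $g>0$. We choose parameters in the following order.

Fix $0<\eta\le1/2$ such that $\eta\sup|V'|\le g/4$, and put $\Lambda=\log\eta^{-1}$.
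Fix $0<\d<\min(1,g)/2$ with $36\d\Lambda\le g/8$, and $j\ge1$ with $2^{-j}\le\d$.
Let $j_0$ be given by Lemma \ref{lm:flat}.
Fix $r_0$ large in terms of $\d$ and $g$, and put $c_0=\b^{-2r_0-2}/4$.
Fix $k$ as in Lemma \ref{lm:flat}, and $j_1$ with $2^{j_1}\ge2k$.
Fix $0<\e<1/4$ with $8k^2j_1\e\le g/8$.
Finally, let $m$ be large in terms of all of these, and let $T$ be large in terms of $m$.

\subsubsection{Cells and good levels}

We call the pair $(n,X)$ of Lemma \ref{lm:typical} a \emph{sample}, and $y=\l^nX$ its frequency.
For $l\in\Z$, put $i(l)=\lfloor l/\log\b\rfloor$. The \emph{cell at level $l$} of the sample is the pair $(n,[X]_{n+i(l)})$.
It confines $y$ to an interval of length at most $2^l$, and it determines the cells at all higher levels.
We say that the level $l$ is \emph{good} for the sample if the conditional variance of $y$ given this cell is at least $c_04^l$.
Otherwise it is \emph{bad}.

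Put $n'=n+i(l)-r_0$, and suppose that $n'\ge0$ and $\theta_{n',r_0}\ge gr_0/2$.
Since $V\ge0$, the entropy of $[X]_{n'}$ given the cell is then at least $gr_0/2$.
A random variable of variance at most $\b^{2n'}/4$ has entropy bounded by an absolute constant with respect to $\cP_{n'}$.
As $r_0$ is large, the conditional variance of $X$ exceeds $\b^{2n'}/4$, so $l$ is good.
By Lemma \ref{lm:typical}, each fixed level is bad with probability at most $\d+o(1)$ as $T\to\infty$.
Since $\sum w_l=\Lambda m$, Markov's inequality shows that for large $T$,
\begin{equation}\label{eq:good}
\sum_{l:\ l-j_0\text{ is bad}}w_l\le8\d\Lambda m
\end{equation}
with probability at least $3/4$.

By Lemma \ref{lm:typical} with $r=m$, Lemma \ref{lm:gibbs} and \eqref{eq:growth}, we also have
\begin{equation}\label{eq:heavy}
Y_m(y)\ge2^{-2\e m}Z_m
\end{equation}
with probability at least $3/4$.
Let $G$ be the event that both \eqref{eq:good} and \eqref{eq:heavy} hold. Its probability is at least $1/2$.

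\subsubsection{A sum of frequencies with large weight}

Take $2k$ independent samples, denote their joint law by $\P$, and put
\[
S=y_1+\dots+y_k-y_{k+1}-\dots-y_{2k}.
\]
Write $\phi(d)=\E[e^{2\pi idy}\,|\,G]$ for a single sample.
By \eqref{eq:positive} and \eqref{eq:heavy}, we have $\sum b_d|\phi(d)|\ge2^{-2\e m}Z_m$.
Conditionally on all samples lying in $G$, the expectation of $Y_m(S)$ is therefore
\[
\sum_db_d|\phi(d)|^{2k}\ge2^{-4k\e m}Z_m,
\]
by Jensen's inequality.
Let $A$ be the event that all samples lie in $G$ and $Y_m(S)\ge2^{-4k\e m-1}Z_m$.
Since $Y_m\le Z_m$, we have $\P(A)\ge2^{-4k\e m-2k-1}$.
Put $\Q=\P(\cdot\,|\,A)$. Its relative entropy satisfies
\begin{equation}\label{eq:tilt}
D(\Q\|\P)=-\log\P(A)\le4k\e m+2k+1 .
\end{equation}
Let $\nu$ be the law of $S$ under $\Q$. We estimate $F(\nu)$ in two ways.

\subsubsection{The upper bound}

For $z\in\T^m$, put
\[
\widetilde Y(z)=\int\frac{\prod_{n<m}\Phi_q(z_n+\l^nv)}{1+\l^{2m}v^2}\,dv .
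\]
Then $\widetilde Y(u(y))=Y_m(y)$, and
\[
\int_{\T^m}\widetilde Y=\pi\b^m\big(q^2+(1-q)^2\big)^m\le\pi .
\]
On $A$, we have $Y_m(S)\ge2^{3gm/4}$, by \eqref{eq:growth} and $4k\e\le g/16$.
By the choice of $\eta$, it follows that $\widetilde Y(u(S)+U)\ge2^{gm/2}$.
So under $\Q$, the point $u(S)+U$ lies in a set of measure at most $\pi2^{-gm/2}$. Thus
\begin{equation}\label{eq:upper}
-F(\nu)\ge gm/2-2 .
\end{equation}

\subsubsection{The lower bound}

Let $\mathcal C_l$ be the tuple of the cells of the $2k$ samples at level $l-j_0$.
Let $t_l$ be the total variation distance between the conditional laws of $\mathcal C_{l-j_1}$ given $\mathcal C_l$ under $\Q$ and under $\P$.
It is a function of $\mathcal C_l$.
We apply Pinsker's inequality, and the chain rule for relative entropy along each residue class of $l$ modulo $j_1$.
This gives $\sum_l\E_\Q t_l^2\le j_1D(\Q\|\P)$, hence
\begin{equation}\label{eq:pinsker}
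\sum_l\Q(t_l>k^{-1/2})\le kj_1D(\Q\|\P).
\end{equation}

Consider a value of $\mathcal C_l$ for which $t_l\le k^{-1/2}$ and the level $l-j_0$ is good for at least $k$ samples.
Given this value, the samples are independent under $\P$.
We can couple them with samples drawn from $\Q$, given the same value, so that $\mathcal C_{l-j_1}$ agrees with probability at least $1-k^{-1/2}$.
When it agrees, the two values of $S$ differ by at most $2k2^{l-j_0-j_1}\le2^{l-j_0}$.
By Lemma \ref{lm:flat}, the conditional law of $S$ under $\Q$ satisfies \eqref{eq:flat}.

Let $B_l$ be the event that $l-j_0$ is bad for more than $k$ samples.
Lemma \ref{lm:torus} and the convexity of $d_l$ now give
\[
d_l(\nu*\chi_l*\chi_l)\le\d w_{l+j}+\d w_l+w_l\Q(B_l)+\Q(t_l>k^{-1/2}).
\]
All samples satisfy \eqref{eq:good} on $A$, so $\sum_lw_l\Q(B_l)\le16\d\Lambda m$.
Summing over $l$ and using \eqref{eq:telescope}, \eqref{eq:tilt} and \eqref{eq:pinsker}, we obtain
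\[
-F(\nu)\le36\d\Lambda m+2kj_1(4k\e m+2k+1)\le gm/4+2kj_1(2k+1).
\]
This contradicts \eqref{eq:upper} for large $m$, and Theorem \ref{th:dim} is proved. \qed

\section{Frequencies that branch at few scales}\label{sc:few}

In this section we prove Theorem \ref{th:few}.
We first show that $V$ is almost additive on sums of independent terms that are usually close to integers.

\begin{lem}\label{lm:additive}
Let $X_1,\dots,X_T$ be independent random variables, and let $\s_1,\dots,\s_T$ be fair signs, independent of each other and of the $X_j$. Then
\[
\E\,V\Big(\sum\s_jX_j\Big)\le\sum\E\,V(X_j)+C\Big(\sum\E\|X_j\|^2\Big)^2 .
\]
\end{lem}

\begin{proof}
We may assume $|X_j|\le1/2$. The function
\[
V(x+y)+V(x-y)-2V(x)-2V(y)
\]
is smooth, periodic and even in each variable, and it vanishes on both axes.
Hence it is at most $C\|x\|^2\|y\|^2$.
Writing $S_j=\s_1X_1+\dots+\s_jX_j$ and averaging over $\s_j$, we get
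\[
\E\,V(S_j)\le\E\,V(S_{j-1})+\E\,V(X_j)+C\,\E S_{j-1}^2\,\E X_j^2 .
\]
Since $\E S_{j-1}^2\le\sum_i\E X_i^2$, the claim follows by summing over $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:few}]
Write $I_i=[iL,(i+1)L)$ for $i\ge0$.
Let $P$ be a set of at most $s$ indices such that $\Lead(\cF)\subset\bigcup_{i\in P}I_i$.
Let $X$ be a random element of $\cF$, chosen with probability proportional to $W(y)2^{-\e E(y)}$. Put
\[
h_i=H(X;iL|(i+1)L),\qquad v_i=\E\,V(X;I_i),\qquad e_i=\E\,E(X;I_i).
\]
Since $\b<2$, we have $h_i\le L+2$. By the choice of $X$,
\begin{equation}\label{eq:free}
\log\sum_{y\in\cF}W(y)2^{-\e E(y)}=H(X)-\sum_iv_i-\e\sum_ie_i .
\end{equation}

Let $[a,b)$ be a maximal interval of indices outside $P$.
Two elements of $\cF$ in the same atom of $\cP_{bL}$ differ by less than $\b^{bL}$, hence by less than $\b^{aL}$.
So $[X]_{aL}$ takes at most three values given $[X]_{bL}$, and $\sum_{a\le i<b}h_i\le2$.
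If $b=\infty$, the same argument gives $H([X]_{aL})\le2$.
There are at most $s+1$ such intervals, so
\begin{equation}\label{eq:gaps}
H(X)\le\sum_{i\in P}h_i+2(s+1).
\end{equation}

Fix $0<\d<1/(L+2)$, small in terms of $\e$. Since $g=0$, we can fix $T=T(L,\d)$ such that
the right hand side of \eqref{eq:gibbs} with $r=TL$ is at most $\d^2T$.
For $i\ge0$ and $x\ge0$, define
\[
a_i={\bf 1}_P(i)(h_i-5)-v_i-C_2\d e_i,\qquad M_x=\sum_{i=x}^{x+2T-1}({\bf 1}_P(i)+e_i),
\]
where $C_2$ is the constant in Lemma \ref{lm:additive}. We claim that
\begin{equation}\label{eq:window}
\sum_{i=x}^{x+T-1}\sum_{j=0}^{T-1}a_{i+j}\le\d TM_x .
\end{equation}

If $P$ does not meet $[x,x+2T)$, the left hand side is not positive and there is nothing to prove.
Otherwise $M_x\ge1$, and we put $\rho=\d/M_x$.
Let $K$ be a random subset of $[0,T)$ that contains each element independently with probability $\rho$.
Take independent copies $X_j$ of $X$ and independent fair signs $\s_j$, and put
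\[
S_K=\sum_{j\in K}\s_j\l^{jL}X_j .
\]
Below, the entropies of $S_K$ are computed for fixed $K$ and then averaged over $K$. Fix $i\in[x,x+T)$.

We first bound the entropy from below. Let $j\in K$, and condition on the signs and on all copies other than $X_j$.
This does not increase the conditional entropy $H(S_K;iL|(i+1)L)$.
After the conditioning, $[S_K]_{iL}$ is the atom containing $X_j$ in a partition into intervals of a fixed length in $(\b^{(i+j)L}/2,\b^{(i+j)L}]$.
Each atom of this partition meets at most three atoms of $\cP_{(i+j)L}$, and vice versa.
The same holds with $i+1$ in place of $i$. Hence
\[
H(S_K;iL|(i+1)L)\ge\max(h_{i+j}-4,0).
\]
If $i+j\in P$, then with probability at least $\rho(1-\rho M_x)=\rho(1-\d)$, the index $j$ is the only element $j'$ of $K$ with $i+j'\in P$.
These events are disjoint for different $j$. Since $\d h_{i+j}\le1$, we obtain
\begin{equation}\label{eq:gain}
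\E_K H(S_K;iL|(i+1)L)\ge\rho\sum_{j=0}^{T-1}{\bf 1}_P(i+j)(h_{i+j}-5).
\end{equation}

Next we bound $V$ from above. For $n\in I_i$, apply Lemma \ref{lm:additive} to the variables ${\bf 1}_{j\in K}\l^{n+jL}X_j$.
They satisfy
\[
\sum_j\E\|{\bf 1}_{j\in K}\l^{n+jL}X_j\|^2=\rho\sum_j\E\|\l^{n+jL}X\|^2\le\rho M_x=\d .
\]
Summing the resulting inequalities over $n\in I_i$ gives
\begin{equation}\label{eq:cost}
\E\,V(S_K;I_i)\le\rho\sum_{j=0}^{T-1}(v_{i+j}+C_2\d e_{i+j}).
\end{equation}

Subtract \eqref{eq:cost} from \eqref{eq:gain} and sum over $i\in[x,x+T)$.
By \eqref{eq:gibbs}, applied for each fixed $K$, the left hand side is at most $\d^2T$.
Dividing by $\rho$ proves \eqref{eq:window}.

Now we sum \eqref{eq:window} over $x\ge0$.
On the left, each $a_i$ occurs at most $T^2$ times, and exactly $T^2$ times if $i\ge2T$.
On the right, $\sum_xM_x\le2T(s+\sum e_i)$. Since $a_i\le L+2$, we get
\[
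\sum_ia_i\le2\d\Big(s+\sum_ie_i\Big)+2T(L+2).
\]
If $(C_2+2)\d\le\e$, this and \eqref{eq:gaps} show that \eqref{eq:free} is at most $8s+2T(L+2)+2$.
The theorem follows.
\end{proof}

\section{Absolute continuity of Bernoulli convolutions}\label{sc:ac}

\subsection{Frequencies of small energy}

Write $\psi=\psi_\l$ and
\[
\Omega_k=\{y\in\Z:E(y)\le k\}.
\]
If $\ell(y)=n\ge D\ge0$, then $|y|\l^n\in[1,\b)$, so by the definition of $\psi$,
\begin{equation}\label{eq:psi}
E(y;[n-D,n])\ge\psi(D).
\end{equation}

\begin{prp}\label{pr:classes}
Suppose that \eqref{eq:dini} holds, and let $\e>0$. There is $L$ such that for all sufficiently large $k$,
the set $\Omega_k$ is finite and can be partitioned into at most $2^{\e k}$ classes with the following property.
For each class $\cF$, the set $\Lead(\cF)$ is contained in a union of at most $\e k$ intervals of the form $[iL,(i+1)L)$.
\end{prp}

\begin{proof}
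Let $L$ be a power of $2$ such that
\[
\sum_{j:\,2^j\ge L}\frac1{\psi(2^j)}\le\frac\e{64}.
\]
Since $\psi$ is non-decreasing, \eqref{eq:dini} implies $\psi(2^j)/j\to\infty$.
By \eqref{eq:psi}, every non-zero $y\in\Omega_k$ satisfies $\psi(\ell(y))\le k$.
Hence $\Omega_k$ is finite, and $\Lead(\Omega_k)\subset[0,2^{N})$ for some $N=o(k)$ with $2^N\ge L$.

Consider a dyadic interval $I=[iD,(i+1)D)\subset[0,2^N)$ of length $D\ge L$.
We say that $I$ is \emph{quiet} for $y$ if $i\ge1$ and
\[
E\big(y;[(i-1)D,(i+1)D)\big)<\psi(D)/4 .
\]
If $I$ is quiet for two distinct integers $y$ and $y'$, then $\ell(y-y')\notin I$.
Indeed, if $n=\ell(y-y')\in I$, then $\|a-a'\|^2\le2\|a\|^2+2\|a'\|^2$ gives $E(y-y';[n-D,n])<\psi(D)$, contrary to \eqref{eq:psi}.

For $y\in\Omega_k$, at most $1+8k/\psi(D)$ intervals of length $D$ are not quiet.
Over all $D$, this is at most $N+1+\e k/8\le\e k/4$ intervals.

We associate a tree with $y$. Its root is $[0,2^N)$. If a node is not quiet and has length greater than $L$, its two halves are its children.
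Other nodes have no children. We record which nodes are quiet.
The tree has at most $\e k/2+1$ nodes and is described by one bit per node, so at most $2^{\e k}$ trees occur.

We partition $\Omega_k$ according to the tree. If $\cF$ is a class, then $\Lead(\cF)$ avoids the quiet nodes of its tree.
So it is contained in the union of the nodes of length $L$ that are not quiet.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

Choose $q\in(0,1/2)$ with $q^2+(1-q)^2=\l$.
Then $q(1-q)<p(1-p)$, so \eqref{eq:margin} holds for some $\kappa>0$.
By Theorem \ref{th:dim}, we have $g(\l,q)=0$.

Put $\e=\kappa/24$, and take $L$ from Proposition \ref{pr:classes}.
Applying Theorem \ref{th:few} to each class, we find that for large $k$,
\[
\sum_{y\in\Omega_k}W(y)\le2^{\e k}\sum_{y\in\Omega_k}W(y)2^{-\e E(y)}
\le2^{\e k}\cdot2^{\e k}\cdot C2^{10\e k}=C2^{\kappa k/2}.
\]
The right hand side of \eqref{eq:margin} varies by a bounded factor on unit intervals. Therefore
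\[
\int|\widehat\mu_{\l,p}(y)|^2dy\le C\sum_{y\in\Z}W(y)2^{-\kappa E(y)}
\le C\sum_{k\ge1}2^{-\kappa k}\sum_{y\in\Omega_k}W(y)<\infty .
\]
By Plancherel's theorem, $\mu_{\l,p}$ has a density in $L^2$. \qed

\subsection{Proof of Proposition \ref{pr:converse}}

Let $x$ attain the minimum in the definition of $\psi(N)$.
For $0\le n\le N$ and $|y-x\b^n|\le1$, we have $E(y)\le\psi(N)+C$.
Since $p\ne1/2$, we have $\Phi_p(t)\ge2^{-C\|t\|^2}$, so $|\widehat\mu_{\l,p}(y)|^2\ge2^{-C\psi(N)-C}$ for these $y$.
They form a set of measure at least $N-C$.
Hence $(N-C)2^{-C\psi(N)}$ is bounded as $N\to\infty$, and the claim follows. \qed

\subsection{Proof of Theorem \ref{th:gauge}}

Put $t_N=\log N(\log\log N)^2$, and let $\cE_N$ be the set of $\l\in(1/2,1)$ with $\psi_\l(N)\le t_N$.
Let $\cE$ consist of the algebraic numbers in $(1/2,1)$ and the numbers that lie in infinitely many $\cE_N$.
Every $\l\notin\cE$ satisfies the hypotheses of Theorem \ref{th:main}.
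It remains to estimate the size of $\cE$, for which we use the argument of Erd\H os and Kahane \cite{E2,Ka}.

Fix $\l_1<1$, and let $\l\in\cE_N$ with $\l\le\l_1$. Take $x$ attaining $\psi_\l(N)$.
Write $x\b^n=K_n+\e_n$ with $K_n\in\Z$ and $|\e_n|\le1/2$. Then $K_n\ge x\b^n/2$, and
\[
K_nK_{n+2}-K_{n+1}^2=-x\b^n(\b^2\e_n-2\b\e_{n+1}+\e_{n+2})+\e_n\e_{n+2}-\e_{n+1}^2 .
\]
Hence, with an absolute constant $C_3$,
\[
|K_{n+2}-K_{n+1}^2/K_n|\le C_3\max(|\e_n|,|\e_{n+1}|,|\e_{n+2}|).
\]
So $K_n$ and $K_{n+1}$ always leave a bounded number of possibilities for $K_{n+2}$.
They determine it if the maximum is less than $1/(2C_3)$.
Since $\sum_{n\le N}\e_n^2\le t_N$, this fails for $O(t_N)$ values of $n\le N-2$.
The numbers $K_0$ and $K_1$ are bounded, so there are at most $N^{O(t_N)}$ possible sequences $K_0,\dots,K_N$.

We have $\l=K_{N-1}/K_N+O(\l_1^N)$.
Thus $\cE_N\cap(1/2,\l_1]$ is covered by $N^{O(t_N)}$ intervals of length $r_N=O(\l_1^N)$.
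For every $\e>0$,
\[
\sum_NN^{O(t_N)}\varphi_\e(r_N)
\le C\sum_N\exp\big(O((\log N\log\log N)^2)-c(\log N)^{2+\e}\big)<\infty,
\]
with constants depending on $\l_1$ and $\e$.
So the set of $\l\le\l_1$ that lie in infinitely many $\cE_N$ is null for the gauge $\varphi_\e$.
Letting $\l_1\to1$ completes the proof. \qed

\end{document}
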